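# Charged drops beyond the critical exponent: sharp isoperimetric inequalities for Riesz capacity and fractional perimeter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Muratov, Novaga and Ruffini solved the charged drop problem in the plane for the critical kernel $|x-y|^{-1}$. We treat the kernels $|x-y|^{-\alpha}$ with $N-1<\alpha<N$ in every dimension $N\ge2$. We prove that balls uniquely maximize Riesz capacity at fixed perimeter. This solves the drop problem without volume constraint and gives an explicit range of charges for the constrained problem. The proof also shows that balls uniquely maximize fractional perimeter at fixed perimeter, which settles a problem of Maz'ya in all dimensions. For $N=2$ and $1<\alpha\le3/2$ we solve the constrained problem for every charge.

## 1. Introduction

Let $N\ge2$, $0<s<1$ and $\alpha=N-s$. Set
$$\mathcal I_\alpha(E)=\frac1{\operatorname{Cap}_\alpha(E)}=\inf_{\mu(E)=1}\iint\frac{d\mu(x)\,d\mu(y)}{|x-y|^\alpha},\qquad P_s(E)=\int_E\int_{E^c}\frac{dx\,dy}{|x-y|^{N+s}},$$
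where $\mu$ ranges over probability measures. Let $P$ be De Giorgi's perimeter and $B$ the closed unit ball. We use the normalized quantities
$$V(E)=\frac{|E|}{|B|},\quad p(E)=\frac{P(E)}{P(B)},\quad C(E)=\frac{\operatorname{Cap}_\alpha(E)}{\operatorname{Cap}_\alpha(B)},\quad J(E)=\frac{P_s(E)}{P_s(B)}.$$
As in [1], $\mathcal A$ is the class of compact sets with $|E|>0$ and $\mathcal H^{N-1}(\partial E)<\infty$. The energy of a drop is
$$\mathcal E_\lambda(E)=p(E)+\frac{\lambda}{C(E)},\qquad\lambda>0 .$$
Minimizing $P+Q^2\mathcal I_\alpha$ at volume $|B|R^N$ is equivalent to minimizing $\mathcal E_\lambda$ over $\mathcal A_1=\{E\in\mathcal A:V(E)=1\}$, with $\lambda=Q^2\mathcal I_\alpha(B)/(P(B)R^{N-1+\alpha})$.

Uniqueness is meant up to translations and null sets. Our results on drops remain true if $P(E)$ is replaced by $\mathcal H^{N-1}(\partial E)$, as in [1]. Indeed, the latter is at least $P(E)$, with equality for finite disjoint unions of balls.

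### Known results

* For $N=2$ and $\alpha=1$, Muratov, Novaga and Ruffini [1] proved that disks maximize capacity at fixed perimeter and that a disk minimizes $\mathcal E_\lambda$ over $\mathcal A$. Over $\mathcal A_1$, the disk is the unique minimizer if $\lambda\le1$, and there is no minimizer if $\lambda>1$.
* For $\alpha<N-1$ there is never a minimizer at fixed volume [2].
* For $N-1\le\alpha<N$, Goldman, Novaga and Ruffini [3] proved that the ball is the unique minimizer at fixed volume for small $\lambda$. For $N=2$ they proved nonexistence for large $\lambda$. Neither threshold is explicit. They raise the question of extending the argument of [1] to $1<\alpha<2$.
* The preprint [4] studies the critical charge in higher dimensions using orthogonal projections. I have seen only excerpts, from which I understand its sharp results to concern $\alpha=N-1$. I claim nothing at that exponent.
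* Balls maximize $\operatorname{Cap}_\alpha$ at fixed *mean width* [5, 6]. In the plane this yields the bound at fixed perimeter. For $N\ge3$ it is weaker than that bound, even for convex sets.
* Maz'ya [7, Problem 1] asked for the best constant in $P_s\le cP^{(N-s)/(N-1)}$. Balls were recently shown to be optimal for $N=2$ [8, 9] and $N=3$ [10].

### New results

Define
$$b=\frac{N-s}{N-1}\left(1-\frac{\sqrt\pi\;\Gamma(\frac{N-s}2)}{\Gamma(\frac N2)\,\Gamma(\frac{1-s}2)}\right).$$
We will see that $s<b<1$. For $N=3$ one has $b=s(3-s)/2$.

**Theorem 1.** *Let $N\ge2$ and $0<s<1$.*

*(a) $C(E)\le J(E)$ for every $E\in\mathcal A$.*

*(b) $J(E)\le1+b\,(p(E)-1)$ for every set of finite perimeter with $V(E)=1$.*

*(c) $J(E)\le p(E)^{\alpha/(N-1)}$ for every set of finite perimeter with $0<|E|<\infty$, and $C(E)\le p(E)^{\alpha/(N-1)}$ for every $E\in\mathcal A$. In each case equality holds only for balls.*

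Part (c) is new for fractional perimeter when $N\ge4$, and for capacity when $N\ge3$. The capacity bound fails for $\alpha<N-1$, as unions of distant balls show.

The threshold for splitting a ball into two balls, not necessarily equal, is
$$\lambda_*=\inf_{0<m<1}\frac{m^{(N-1)/N}+(1-m)^{(N-1)/N}-1}{1-\big(m^{\alpha/N}+(1-m)^{\alpha/N}\big)^{-1}} .$$

**Theorem 2.** *Let $N\ge2$ and $N-1<\alpha<N$.*

*(a) For every $\lambda>0$, the unique minimizer of $\mathcal E_\lambda$ over $\mathcal A$ is the ball of radius $(\lambda\alpha/(N-1))^{1/(N-1+\alpha)}$.*

*(b) If $\lambda\le1/b$, then $B$ is the unique minimizer of $\mathcal E_\lambda$ over $\mathcal A_1$. If $\lambda<1/b$, the same holds for the fixed-voltage energy $p-\lambda C$.*

*(c) $B$ does not minimize $\mathcal E_\lambda$ over $\mathcal A_1$ if $\lambda>\lambda_*$. Moreover $1<1/b\le\lambda_*$, and $\lambda_*\to1$ as $\alpha\downarrow N-1$.*

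**Theorem 3.** *Let $N=2$ and $1<\alpha\le3/2$. For every $\lambda>0$,*
$$\inf_{\mathcal A_1}\mathcal E_\lambda=e(\lambda):=\inf\Big\{\sum_{i=1}^n r_i+\frac{\lambda}{\sum_{i=1}^n r_i^\alpha}\ :\ n\ge1,\ r_i>0,\ \sum_{i=1}^n r_i^2=1\Big\}.$$
*If $\lambda\le\lambda_*$, the disk is the unique minimizer. If $\lambda>\lambda_*$, there is no minimizer.*

I do not determine the exact threshold for $N\ge3$, or for $N=2$ and $\alpha>3/2$. There Theorem 2 places the loss of minimality of the ball in $[1/b,\lambda_*]$.

The main new tool is Lemma 5, a symmetrization that *increases* a directional fractional perimeter and requires no convexity.

We use one standard fact repeatedly. If $E\in\mathcal A$, then $\mathcal H^\alpha(\partial E)=0$, so measures of finite energy do not charge $\partial E$ [11]. Hence
$$\operatorname{Cap}_\alpha(E)=\sup\{\operatorname{Cap}_\alpha(K):K\subset\operatorname{int}E\text{ compact}\}.\tag{1}$$
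Mollification does not increase Riesz energy. So $\mathcal I_\alpha(E)$ can be computed using only probability densities supported in $E$.

## 2. Proof of Theorem 1(a)

Put $\beta=1-s$. On the line, let $\operatorname{cap}$ be the capacity for the kernel $|t|^{-\beta}$, normalized so that $\operatorname{cap}[0,l]=l^\beta$.

**Lemma 4.** *If $A=\bigcup_{k=1}^n[x_{2k-1},x_{2k}]$ with $x_1<\dots<x_{2n}$, then*
$$\operatorname{cap}A\le\sum_{i<j}(-1)^{j-i+1}(x_j-x_i)^\beta=s\beta\int_0^\infty|A\setminus(A-h)|\,\frac{dh}{h^{1+s}} .$$

*Proof.* For $h\ge0$ we have
$$|A\setminus(A-h)|=\sum_{i<j}(-1)^{j-i+1}\min(x_j-x_i,h).$$
Indeed, both sides vanish at $0$, are eventually constant, and have second derivative $\sum_{i<j}(-1)^{i+j}\delta_{x_j-x_i}$ on $(0,\infty)$. Integration gives the stated equality.

Let $\mathcal R$ be the range of the symmetric $s$-stable process on $\mathbb R$, started at $x$. Points are polar, and the probability of hitting a compact set $K$ is its capacitary potential for the kernel $|t|^{-\beta}$ [12, Ch. VI]. Hence $|x|^\beta\,\mathbb P_x(\mathcal R\cap K\ne\emptyset)\to c\operatorname{cap}K$ as $x\to\infty$, with $c=c(s)>0$. It therefore suffices to show that, when $\mathcal R$ avoids the points $x_i$,
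$$\sum_{i<j}(-1)^{j-i+1}\mathbf 1\{\mathcal R\cap[x_i,x_j]\ne\emptyset\}\ \ge\ \mathbf 1\{\mathcal R\cap A\neq\emptyset\}.$$

The set $\mathcal R$ cuts $x_1,\dots,x_{2n}$ into blocks of consecutive points. The sum of $(-1)^{j-i+1}$ over all pairs among $k$ consecutive points is $\lfloor k/2\rfloor$. So the left side equals $n-\sum_{\text{blocks}}\lfloor k/2\rfloor$, which is half the number of blocks of odd size. A point of $\mathcal R\cap A$ has an odd number of the $x_i$ on each side, and so forces at least two odd blocks. ∎

We now slice along lines, in the spirit of Mattila's projection bound [13]. Parametrize lines by $\ell=y+\mathbb Rv$ with $v\in S^{N-1}$ and $y\in v^\perp$, and put $d\ell=dy\,dv$.

Let $E\in\mathcal A$. Since $\mathcal H^{N-1}(\partial E)<\infty$, almost every line meets $\partial E$ in a finite set. So $E_\ell=\{t:y+tv\in E\}$ is a finite union of intervals and points.

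Let $f$ be a probability density on $E$ with $\alpha$-energy $I(f)$. Let $M_\ell$ and $I_\ell$ be the mass and the $\beta$-energy of $t\mapsto f(y+tv)$, and put $S_\ell=\int_0^\infty|E_\ell\setminus(E_\ell-h)|h^{-1-s}dh$. Polar coordinates give
$$\int M_\ell\,d\ell=|S^{N-1}|,\qquad\int I_\ell\,d\ell=2I(f),\qquad\int S_\ell\,d\ell=P_s(E).$$
By Lemma 4, $M_\ell^2\le c_sS_\ell I_\ell$, where $c_s$ is the constant giving equality for an interval with its equilibrium density. By Cauchy–Schwarz,
$$|S^{N-1}|^2\le2c_s\,P_s(E)\,I(f).\tag{2}$$

Now take $E=B$ and $f$ proportional to $(1-|x|^2)^{-s/2}$. On a chord $[-a,a]$ this is a fixed multiple of $(a^2-t^2)^{-s/2}$, which is proportional to the equilibrium density of that interval [11]. Also $M_\ell$, $S_\ell$ and $I_\ell$ are all proportional to $a^\beta$. So (2) is an equality in this case. Thus $\operatorname{Cap}_\alpha(E)\le2c_s|S^{N-1}|^{-2}P_s(E)$, with equality for $B$. ∎

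## 3. A reverse symmetrization

Put $d=N-1$, and let $\omega$ be the volume of the unit ball of $\mathbb R^d$. For a unit vector $v$ and $a_1,a_2\ge0$, define
$$Q_{E,v}(a_1,a_2)=\frac1{2\omega}\int_{\partial E}\max\big(a_1|\nu'|,\ a_2|\nu\cdot v|\big)\,d\mathcal H^{d},$$
where $\nu$ is the unit normal and $\nu'$ is its projection onto $v^\perp$.

**Lemma 5.** *Let $E$ be a bounded polyhedral set of positive volume, with no facet parallel to $v$. There are $Z\in(0,\infty)$ and a bounded nonincreasing function $r:(0,Z)\to(0,\infty)$ such that $2\omega\int_0^Zr^d=|E|$,*
$$|E\setminus(E-2zv)|\le2\omega\int_0^{\min(z,Z)}r^d\qquad(z\ge0),\tag{3}$$
*and, for almost every $z\in(0,Z)$ and all $a_1,a_2\ge0$,*
$$a_1\,d\int_0^zr^{d-1}+a_2\,r(z)^d\le Q_{E,v}(a_1,a_2).\tag{4}$$

One should think of $r(|z|)$ as the radius at height $z$ of a body of revolution.

*Proof.* For $y\in v^\perp$ let $E_y=\{t:y+tv\in E\}$. For $z\ge0$ put
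$$L(y)=\tfrac12|E_y|,\qquad G(y,z)=\tfrac12|E_y\setminus(E_y-2z)|,\qquad H=\max\{G,\min(L,z)\}.$$
The facets lie on finitely many affine graphs over $v^\perp$, so $|E_y\triangle E_{y'}|\le c|y-y'|$. The number of intervals in $E_y$ is bounded. Thus these three functions are Lipschitz, with bounded support in $y$. Moreover
$$\min(L,z)\le H(\cdot,z)\le L.\tag{5}$$

*Step 1: a pointwise inequality.* Near almost every $y$, the endpoints $x_1<\dots<x_{2n}$ of $E_y$ are affine functions of $y$. Put $e_i^\pm=\mathbf 1_{E_y}(x_i\pm2z)$. Differentiating $2G=|E_y|-\int\mathbf 1_{E_y}(t)\mathbf 1_{E_y}(t+2z)\,dt$ gives, almost everywhere,
$$\nabla_yG=\tfrac12\sum_i(-1)^i(1-e_i^+-e_i^-)\nabla x_i,\qquad\partial_zG=\tfrac12\sum_i(-1)^i(e_i^--e_i^+).$$
For each $i$, one of the numbers $|1-e_i^+-e_i^-|$ and $|e_i^--e_i^+|$ is $1$ and the other is $0$. Therefore
$$a_1|\nabla_yG|+a_2|\partial_zG|\le\tfrac12\sum_i\max(a_1|\nabla x_i|,a_2).$$

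The function $\min(L,z)$ obeys the same bound. Its gradient is almost everywhere $(\nabla L,0)$ or $(0,1)$, and the second case requires $n\ge1$. Hence $H$ obeys the bound too.

Put $g(z)=\int H(y,z)\,dy$. Integrating in $y$ and using the area formula, we get for almost every $z$
$$a_1\int|\nabla_yH(y,z)|\,dy+a_2\,g'(z)\le\omega\,Q_{E,v}(a_1,a_2).\tag{6}$$

*Step 2: the profile.* The function $g$ is Lipschitz, $g(0)=0$, and $g\le|E|/2$ with equality for large $z$. Let $\hat g$ be its least concave majorant, and let $Z$ be the first point where $\hat g=|E|/2$. Define $r$ by $\omega r^d=\hat g'$, using right derivatives. Then (3) follows from $G\le H$ and $g\le\hat g$. Define a continuous increasing function $\Theta$ on $[0,|E|/2]$ by
$$\Theta(\hat g(z))=d\,\omega\int_0^zr^{d-1}\qquad(0\le z\le Z).$$

We claim that
$$\int|\nabla_yH(y,z)|\,dy\ge\Theta(g(z)).\tag{7}$$
Fix $z$, and choose $z'\in[0,Z]$ with $\hat g(z')=g(z)$. Put $\mu(u)=|\{H(\cdot,z)>u\}|$ and $m=\hat g'\,\mathbf 1_{(0,z')}$. Both functions are nonincreasing and have integral $g(z)$. By (5),
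$$\int_0^u\mu=\int\min(H(y,z),u)\,dy\le\min(g(u),g(z))\le\int_0^um .$$
For $c>0$ we have $\int(\mu-c)_+=\max_u\big(\int_0^u\mu-cu\big)$, and likewise for $m$. It follows that $\int\min(\mu,c)\ge\int\min(m,c)$.

Let $\phi(t)=t^{1-1/d}$ for $t>0$, and $\phi(0)=0$. This function is a positive mixture of the functions $\min(t,c)$, or an increasing limit of multiples of them when $d=1$. So $\int\phi(\mu)\ge\int\phi(m)$. The coarea formula and the isoperimetric inequality in $\mathbb R^d$ now give
$$\int|\nabla_yH|\,dy\ge d\,\omega^{1/d}\int\phi(\mu)\ge d\,\omega^{1/d}\int\phi(m)=\Theta(g(z)),$$
which is (7).

*Step 3: passing to $\hat g$.* By (6) and (7),
$$a_1\Theta(g)+a_2g'\le\omega\,Q_{E,v}(a_1,a_2)\quad\text{almost everywhere.}\tag{8}$$
Let $\hat g$ be differentiable at $z\in(0,Z)$, with tangent line $T$. Let $z_1\in[z,Z]$ be the last point where $\hat g=T$. Since $\hat g$ is locally affine on $\{\hat g>g\}$, we have $g(z_1)=\hat g(z_1)$. Since $g\le T$, we have $g(z_1)-g(z_1-\varepsilon)\ge\varepsilon\hat g'(z)$. Average (8) over $(z_1-\varepsilon,z_1)$ and let $\varepsilon\to0$ to obtain
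$$a_1\Theta(\hat g(z_1))+a_2\hat g'(z)\le\omega\,Q_{E,v}(a_1,a_2).$$
As $\Theta(\hat g(z_1))\ge\Theta(\hat g(z))$, this proves (4). ∎

## 4. Proofs of Theorems 1(b), 1(c) and 2

**Proof of Theorem 1(b).** A set of finite volume and perimeter is an $L^1$ limit of bounded polyhedral sets whose perimeters converge to its own [14, Ch. 13]. By Fatou's lemma and rescaling, we may assume that $E$ is polyhedral.

*Weights.* For $0<t<1$ put $\rho(t)=\sqrt{1-t^2}$ and
$$W(t)=\int_t^1\frac{\rho(u)^d}{u^{1+s}}\,du,\qquad R_1(t)=s\int_t^1\frac{uW(u)}{\rho(u)^{d+2}}\,du,\qquad R_2=R_1+\frac{sW}{\rho^d}.$$
We have $W=O(t^{-s})$ at $0$ and $W=O(\rho^{d+2})$ at $1$. So $R_1$ and $R_2$ are positive, integrable, and $O(\rho^2)$ at $1$. Differentiation shows that
$$(\rho R_1)'=-tR_2/\rho,\qquad(d-1)R_1+R_2=t^{-s}-1.\tag{9}$$
For a positive function $x$ on $(0,1)$, define
$$\mathcal F(x)=\int_0^1\rho^d\Big(d\,R_1x^{1/d}+\frac{R_2}x\Big)dt,\qquad j_0=\int_0^1t^{-s}\rho^d\,dt=\int_0^1W\,dt .$$

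*Transport.* Fix $v$ parallel to no facet, and take $r$ from Lemma 5. As in the classical transport proof of the Brunn–Minkowski inequality, define $z:[0,1)\to[0,Z)$ by $\int_0^{z(t)}r^d=\int_0^t\rho^d$. This map is onto because $V(E)=1$. It is locally bi-Lipschitz, with $x(t):=z'(t)=\rho(t)^d/r(z(t))^d$ almost everywhere.

Inequality (4) at $z(t)$, with $(a_1,a_2)=(t,\rho(t))$, reads
$$t\,d\int_0^t\rho^{d-1}x^{1/d}\,du+\frac{\rho(t)^{d+1}}{x(t)}\le Q_{E,v}(t,\rho(t)).\tag{10}$$
Multiply by $R_2/\rho$ and integrate. The first identity in (9) gives
$$\mathcal F(x)\le q_E(v):=\int_0^1\frac{R_2}\rho\,Q_{E,v}(t,\rho(t))\,dt .$$

For $E=B$ and $x\equiv1$, (10) is an equality: the maximum in the definition of $Q_{B,v}$ is its first entry exactly on the band $|\nu\cdot v|\le t$. Hence $q_B=\mathcal F(1)$. The average over $v$ of the integrand of $Q_{E,v}$ does not depend on $\nu$. Therefore
$$\operatorname{avg}_v q_E(v)=p(E)\,\mathcal F(1).\tag{11}$$

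*The nonlocal term.* Jensen's inequality gives $z(t)^{-s}\le t^{-1-s}\int_0^tx^{-s}$. Also $x^{-s}-1\le s(x^{-1}-1)$. Consequently
$$\int_0^Zz^{-s}r^d\,dz-j_0=\int_0^1z(t)^{-s}\rho^d\,dt-j_0\le\int_0^1W(x^{-s}-1)\le\int_0^1\rho^d(R_2-R_1)(x^{-1}-1).$$
The last integral equals
$$\mathcal F(x)-\mathcal F(1)-\int_0^1\rho^dR_1\big(d\,x^{1/d}+x^{-1}-d-1\big),$$
which is at most $\mathcal F(x)-\mathcal F(1)$ by the arithmetic–geometric mean inequality. Using (3), we conclude that
$$\frac{s}{2^{1-s}\omega}\int_0^\infty|E\setminus(E-hv)|\frac{dh}{h^{1+s}}\le\int_0^Zz^{-s}r^d\,dz\le j_0+q_E(v)-\mathcal F(1).$$
For $E=B$ the left side equals $j_0$. Its average over $v$ is a constant multiple of $P_s(E)$, and hence equals $j_0J(E)$. By (11),
$$J(E)\le1+\frac{\mathcal F(1)}{j_0}\,(p(E)-1).$$

*The constant.* We have $\mathcal F(1)=N\int\rho^dR_1+sj_0$. The second identity in (9) gives $d\int\rho^dR_1=(1-s)j_0-\int\rho^d$. Thus
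$$s<\frac{\mathcal F(1)}{j_0}=\frac{N-s}{N-1}-\frac{N}{N-1}\,\frac{\int_0^1\rho^d}{j_0}=b,$$
where the last step evaluates two beta integrals. Finally, $b<1$ because $N\int_0^1\rho^d\ge N\int_0^1(1-t)^d\,dt=1>(1-s)j_0$. ∎

**Proof of Theorem 1(c).** Both inequalities are scale invariant, so assume $V(E)=1$. If $E$ is not a ball, then $p>1$, and $1+b(p-1)<p<p^{\alpha/(N-1)}$. Now apply (a) and (b). ∎

**Proof of Theorem 2.** (a) By Theorem 1(c), any set other than a ball has strictly greater energy than the ball of equal perimeter. It remains to minimize $R^{N-1}+\lambda R^{-\alpha}$ over $R>0$.

(b) If $V=1$ and $p>1$, then $C\le1+b(p-1)$, and hence $1/C>1-b(p-1)$. Both claims follow.

(c) When finitely many compact sets move infinitely far apart, the capacity of their union tends to the sum of their capacities. So two distant balls beat $B$ when $\lambda>\lambda_*$. By (b), it follows that $\lambda_*\ge1/b>1$. As $\alpha\downarrow N-1$, the quotient defining $\lambda_*$ tends to $m^{(N-1)/N}+(1-m)^{(N-1)/N}$, which is arbitrarily close to $1$ for small $m$. ∎

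## 5. Connected planar sets

From now on $N=2$, $\sigma=s/2$ and $\alpha=2(1-\sigma)$. We use two known facts.

**Extension** ([15]; see also [3, §2] and [16, §2.2]). For compact $K$, $\operatorname{Cap}_\alpha(K)$ is a constant multiple of
$$\mathcal D(K)=\inf\int_{\mathbb R^2\times(0,\infty)}z^{1-s}|\nabla U|^2 .$$
The infimum is over compactly supported Lipschitz functions on the closed half-space with $U=1$ on $K\times\{0\}$.

**Parallel curves** (Sz.-Nagy [17]). Consider a smooth Jordan curve of length $L$. For almost every $t>0$, the exterior points at distance $t$ from it form a set of length at most $L+2\pi t$. For almost every $t$ below the inradius, the interior points at distance $t$ form a set of length at most $L-2\pi t$.

Our test functions have the form $U=f(\Xi)$, where $\Xi\ge0$ vanishes on $K\times\{0\}$ and the Lipschitz function $f$ equals $1$ near $0$ and $0$ near $\infty$. If the energy of $U$ is at most $\int_0^\infty f'^2w$ for all such $f$, then
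$$1/\mathcal D(K)\ge\int_0^\infty1/w .\tag{12}$$
To see this, take $f'$ proportional to $1/w$ on $[\varepsilon,1/\varepsilon]$ and let $\varepsilon\to0$.

In the conformal coordinates $r+iz=R\cosh(\xi+i\eta)$, with $\xi>0$ and $0<\eta<\pi/2$,
$$z^{1-s}(U_r^2+U_z^2)\,r\,dr\,dz=R^\alpha(U_\xi^2+U_\eta^2)(\sinh\xi\sin\eta)^{1-s}\cosh\xi\cos\eta\,d\xi\,d\eta.\tag{13}$$
Take $R=1$ and $r=|x|$, and apply Cauchy–Schwarz along each $\xi$-line. This gives
$$\mathcal D(B)\ge\frac{2\pi}{\alpha\kappa},\qquad\kappa=\int_0^\infty\frac{\sinh^{s-1}\xi}{\cosh\xi}\,d\xi=\frac\pi{2\sin\pi\sigma}.\tag{14}$$

**Lemma 6.** *If the compact set $F$ is bounded by a smooth Jordan curve, then, with $V=V(F)$ and $p=p(F)$,*
$$C(F)^{1/\sigma}\le V^{1/\sigma-2}\big((1-\sigma)p^2+\sigma V\big).$$

*Proof.* We adapt the parallel coordinates of Payne and Weinberger [18]. Let $\pi a(t)$ be the area of the part of $F$ within distance $t$ of $\partial F$. Put
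$$\varphi=p+\operatorname{dist}(\cdot,F)\ \text{ outside }F,\qquad\varphi=\sqrt{p^2-a(\operatorname{dist}(\cdot,\partial F))}\ \text{ in }F .$$
Below the inradius we have $0\le a'\le2(p-t)$. Hence $p^2-a\ge(p-t)^2\ge(a'/2)^2$, and $\varphi$ is $1$-Lipschitz.

The image of Lebesgue measure under $\varphi$ is at most the measure $2\pi r\,dr$ on $[r_0,\infty)$, where $r_0^2=p^2-V$. This holds by construction inside $F$, and by the bound on parallel curves outside.

Let $\Xi(x,z)$ be the $\xi$-coordinate of $(\varphi(x),z)$, with $R=p$. Integrate (13) over $\{r>r_0\}$, that is, over $\cos\eta>r_0/(p\cosh\xi)$. This shows that (12) applies with
$$w(\xi)=\frac{2\pi}\alpha\,\sinh^{1-s}\xi\,\cosh\xi\,\big(V+r_0^2\tanh^2\xi\big)^{1-\sigma}.$$
Under the probability density $\kappa^{-1}\sinh^{s-1}\xi/\cosh\xi$, the variable $Y=\tanh^2\xi$ has law $\operatorname{Beta}(\sigma,1-\sigma)$. With $\delta=r_0^2/V$, (12) and (14) give
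$$V^{1-\sigma}/C(F)\ge\mathbb E(1+\delta Y)^{\sigma-1}={}_2F_1(1-\sigma,\sigma;1;-\delta)=\mathbb E(1+\delta Y')^{-\sigma},$$
where $Y'$ has law $\operatorname{Beta}(1-\sigma,\sigma)$. Here we used Euler's integral and the symmetry of ${}_2F_1$ in its first two parameters. By Jensen's inequality the right side is at least $(1+(1-\sigma)\delta)^{-\sigma}$, which is the claim. ∎

**Lemma 7.** *Let $1/2\le s<1$. If $E$ is smooth, compact and connected, with $V(E)=1$, then $C(E)^{1/s}\le0.65+0.675\,p(E)$.*

*Proof.* Following Szegő's method of parallel surfaces, let $\Xi$ be the distance to $E\times\{0\}$. Apply the bounds on parallel curves to the outer boundary and to each hole. They show that $\{\operatorname{dist}(\cdot,E)=t\}$ has length at most $2\pi(p+t)$ for almost every $t>0$. Polar coordinates in $(t,z)$ then show that (12) applies with
$$w(u)=\pi u^{1-s}\Big(1+2c_1pu+\frac{u^2}{1-\sigma}\Big),\qquad c_1=\int_0^{\pi/2}\sin^{1-s}\eta\,d\eta .$$

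Put $\gamma(s)=c_1\sqrt{1-\sigma}$. Since $c_1\int_0^{\pi/2}\sin^{2-s}\eta\,d\eta=\pi/(2\alpha)$, the ratio $c_1/\int_0^{\pi/2}\sin^{2-s}\eta\,d\eta$ equals $4\gamma^2/\pi$. This ratio increases with $s$, by log-convexity of moments. So $\gamma(s)\ge\gamma(1/2)=1.0376\ldots>1$, and we may define $\theta>0$ by $\cosh\theta=\gamma(s)p$. Partial fractions give
$$\int_0^\infty\frac{u^{s-1}\,du}{1+2u\cosh\theta+u^2}=\frac{\pi\sinh((1-s)\theta)}{\sin(\pi s)\sinh\theta}.$$
Thus (12) and (14) yield $1/C(E)\ge K(s)$, where, for this fixed $\theta$,
$$K(\tau)=\Big(1-\frac\tau2\Big)^{\tau/2-1}\frac{\sinh((1-\tau)\theta)}{\sin(\pi(1-\tau)/2)\,\sinh\theta},\qquad0\le\tau<1 .$$

The inequalities $\sinh x\ge x$ and $\csc^2x\ge x^{-2}+1/3$ give $(\log K)''\ge\pi^2/12-1/2>0.32$. Since $K(0)=1$, the function $\tau^{-1}\log K(\tau)-0.16\,\tau$ is nondecreasing. Also $K(1/2)^2=(4/3)^{3/2}/(1+\cosh\theta)$. Therefore
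$$C(E)^{1/s}\le(3/4)^{3/2}\,e^{-0.16(s-1/2)}\,(1+\gamma(s)p).$$

From $c_1=\frac{\sqrt\pi}2\Gamma(\frac\alpha2)/\Gamma(\frac{\alpha+1}2)$ we get
$$(\log\gamma)''=\int_0^\infty\frac{te^{-\alpha t}}{1+e^{-t}}\,dt-\frac1{2\alpha^2}\ge0 .$$
At the endpoints, $\gamma(1/2)<1.038$ and $\gamma(1)=\pi/\sqrt8<1.038\,e^{0.08}$. Hence $\gamma(s)\le1.038\,e^{0.16(s-1/2)}$ on $[1/2,1]$. We obtain $C(E)^{1/s}\le(3/4)^{3/2}(1+1.038p)\le0.65+0.675p$. ∎

A family of $n$ equal, infinitely distant disks with $V=1$ has $(p,1/C)=(\sqrt n,n^{-\sigma})$. Let $\Pi:[1,\infty)\to(0,1]$ be the piecewise affine function through these points.

**Proposition 8.** *Let $1/2\le s<1$, and define*
$$\Psi(p)=\begin{cases}1-2\sigma(1-\sigma)(p-1),&1\le p\le\sqrt2,\\(0.989\,p)^{-s},&\sqrt2<p\le2.03,\\(0.996\,p)^{-s},&p>2.03.\end{cases}$$
*Then $\Psi\ge\Pi$, and $\Psi-\Pi$ is bounded away from zero on compact subsets of $(1,\infty)$. Every smooth compact connected set $E$ with $V(E)=1$ satisfies $1/C(E)\ge\Psi(p(E))$.*

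*Proof. Comparison with $\Pi$.* On $[1,\sqrt2]$ we compare slopes. Using $1-e^{-x}\ge x-x^2/2$ and $\sigma\ge1/4$,
$$\frac{1-2^{-\sigma}}{\sqrt2-1}\ge\sigma(1.67-0.58\sigma)>2\sigma(1-\sigma).$$
On $[\sqrt n,\sqrt{n+1}]$, concavity of $x\mapsto x^s$ gives
$$p\,\Pi(p)^{1/s}\le\frac{p(\sqrt n+\sqrt{n+1}-p)}{\sqrt{n(n+1)}}\le\frac{(\sqrt n+\sqrt{n+1})^2}{4\sqrt{n(n+1)}} .$$
The right side decreases with $n$. It is less than $1/0.9897$ for $n=2$, and less than $1/0.9968$ for $n=4$. This proves the assertions about $\Psi-\Pi$.

*The capacity bound.* Write $p=p(E)$. If $p>2.03$, then $0.65+0.675p\le0.996p$, and Lemma 7 applies.

Suppose $p\le2.03$. Let $F$ be $E$ with its holes filled, and write $V=V(F)=1+q^2$ with $q\ge0$. The isoperimetric inequality, applied to $F$ and to the union of the holes, gives $\sqrt{1+q^2}\le p(F)\le p-q$. In particular $q\le q_1:=(p^2-1)/(2p)$.

Put $k=1/\sigma-1\in(1,3]$. Lemma 6 gives
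$$C(E)^{1/\sigma}\le C(F)^{1/\sigma}\le\sigma+(1-\sigma)\Big(V^{k-1}(p-q)^2+\frac{V^k-1}k\Big).$$
The bracket is nondecreasing in $k$ because $V\ge1$. Replacing $k$ by $3$, we find
$$C(E)^{1/\sigma}\le1+\tfrac43(1-\sigma)(y(q)-1),\qquad y(q)=\tfrac14(1+q^2)^2\big(3(p-q)^2+1+q^2\big).\tag{15}$$
We compute
$$y'(q)=\tfrac32(1+q^2)\big(4q^3-5pq^2+2(p^2+1)q-p\big).$$
The cubic factor is increasing, since its derivative has discriminant $4p^2-96<0$. So $y$ attains its maximum over $[0,q_1]$ at an endpoint:
$$y(q)\le y_*:=\max\Big\{\frac{3p^2+1}4,\ \Big(\frac{p^2+1}{2p}\Big)^6\Big\}.$$

If $p\le\sqrt2$, put $\Delta=p^2-1\le1$. The second entry is at most $(1+\Delta/8)^3\le1+3\Delta/4$, which is the first entry. Then (15) gives $1/C(E)\ge(\sigma+(1-\sigma)p^2)^{-\sigma}$. This function of $p$ is convex on $[1,\infty)$, and $\Psi$ is its tangent at $p=1$.

If $\sqrt2<p\le2.03$, the first entry is at most $7p^2/8$. With $p=e^u$, the function $p^{-1}\big(\frac{p^2+1}{2p}\big)^3=e^{-u}\cosh^3u$ is convex in $u$. Its values at the two endpoints are $27/32$ and $0.9884\ldots$. Thus $y_*\le(0.989p)^2$. Since $\frac43(1-\sigma)\le1\le y_*$, (15) gives $C(E)^{2/s}\le(0.989p)^2$. ∎

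## 6. Proof of Theorem 3

Here $1/2\le s<1$. Families of distant disks show that $\inf_{\mathcal A_1}\mathcal E_\lambda\le e(\lambda)$.

*Step 1: replacing components by disks.* Since $\Pi$ is piecewise affine, for all $p\ge1$ and $\lambda'\ge0$ we have
$$p+\lambda'\Pi(p)\ge\min_n(\sqrt n+\lambda'n^{-\sigma}).\tag{16}$$
Consider a smooth compact set with $V=1$. Let its components have normalized areas, perimeters and capacities $V_i,p_i,C_i$. Let $\theta_i\ge0$ with $\sum\theta_i=1$.

By Proposition 8, (16) and scaling, for each $i$ there is a finite family of equal disks of total normalized area $V_i$ such that
$$p_i+\lambda\theta_i^2/C_i\ge p_i'+\lambda\theta_i^2/C_i'.$$
Here $p_i'$ is the sum of their radii, and $C_i'$ is the sum of the $\alpha$-th powers of their radii. Since $\sum\theta_i^2/C_i'\ge1/\sum C_i'$, we obtain
$$\sum_i\big(p_i+\lambda\theta_i^2/C_i\big)\ge e(\lambda).\tag{17}$$

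*Step 2: the lower bound.* Let $E\in\mathcal A_1$. Suitable superlevel sets of mollifications of $\mathbf 1_E$ are smooth, compact and uniformly bounded, and their areas and perimeters converge to those of $E$ [14, Ch. 13]. They eventually contain each compact subset of $\operatorname{int}E$. By (1), after rescaling we get smooth sets $E_k$ with
$$V(E_k)=1,\qquad p(E_k)\to p(E),\qquad\limsup\mathcal E_\lambda(E_k)\le\mathcal E_\lambda(E).$$

Let $\theta_1\ge\theta_2\ge\cdots$ be the masses that the equilibrium measure of $E_k$ gives to its components. We suppress the index $k$. Since the diameters are bounded, there is $c>0$, independent of $k$, such that
$$\mathcal E_\lambda(E_k)\ge\sum_i\big(p_i+\lambda\theta_i^2/C_i\big)+c\Big(1-\sum_i\theta_i^2\Big).\tag{18}$$
Together with (17), this proves $\mathcal E_\lambda(E)\ge e(\lambda)$.

*Step 3: every minimizer is a disk.* Suppose $\mathcal E_\lambda(E)=e(\lambda)$. Then (17) and (18) give $\theta_1\to1$ and
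$$p(E_k)+\lambda\theta_1^2/C_1\le e(\lambda)+o(1).\tag{19}$$
Applying (17) with the weights $C_i/\sum_jC_j$ gives $e(\lambda)\le p(E_k)+\lambda/\sum_jC_j$. Since $C_1$ is bounded, we deduce $\theta_1^2\le C_1/\sum_jC_j+o(1)$. Hence $\sum_{i\ge2}C_i\to0$. Testing each component with its uniform measure gives $V_i\le c'C_i$ with a fixed constant $c'$. Therefore $V_1\to1$.

Let $\hat E_k$ be the first component, rescaled so that $V(\hat E_k)=1$. By Proposition 8, (16) and (19),
$$e(\lambda)+\lambda(\Psi-\Pi)(p(\hat E_k))+\sum_{i\ge2}p_i\le\mathcal E_\lambda(\hat E_k)+\sum_{i\ge2}p_i\le e(\lambda)+o(1).$$
The numbers $p(\hat E_k)$ are bounded, so $p(\hat E_k)\to1$ and $\sum_{i\ge2}p_i\to0$. Thus $p(E)=1$, and $E$ is a disk.

*Step 4: the threshold.* It remains to show that $e(\lambda)=1+\lambda$ exactly when $\lambda\le\lambda_*$. If $\lambda>\lambda_*$, two disks give $e(\lambda)<1+\lambda$.

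Let $\lambda\le\lambda_*$, and take radii $r_1\ge\dots\ge r_n$ with $\sum r_i^2=1$. For $n\le2$ the energy is at least $1+\lambda$, by the definition of $\lambda_*$. For $n\ge3$ put
$$R^2=r_1^2+r_2^2,\qquad c=r_1^\alpha+r_2^\alpha,\qquad c'=\sum_{i\ge3}r_i^\alpha,\qquad\theta=\frac c{c+c'} .$$
Since $r^{\alpha-2}$ is decreasing, $\theta\le R^2$. Hence $\lambda\theta^2R^{-1-\alpha}\le\lambda R^{3-\alpha}\le\lambda_*$. By scaling, the case $n=2$ gives
$$r_1+r_2+\lambda\theta^2/c\ge R+\lambda\theta^2/R^\alpha .$$
Moreover
$$\frac1{c+c'}=\frac{\theta^2}c+\frac{(1-\theta)^2}{c'},\qquad\frac{\theta^2}{R^\alpha}+\frac{(1-\theta)^2}{c'}\ge\frac1{R^\alpha+c'} .$$
So merging the two largest disks does not increase the energy. Induction on $n$ gives $e(\lambda)=1+\lambda$. ∎

## References

1. C. B. Muratov, M. Novaga, B. Ruffini, *On equilibrium shape of charged flat drops*, Comm. Pure Appl. Math. 71 (2018).
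2. M. Goldman, M. Novaga, B. Ruffini, *Existence and stability for a non-local isoperimetric model of charged liquid drops*, Arch. Ration. Mech. Anal. 217 (2015).
3. M. Goldman, M. Novaga, B. Ruffini, *Rigidity of the ball for an isoperimetric problem with strong capacitary repulsion*, arXiv:2201.04376.
4. *On minima of conducting Riesz drops in higher dimensions*, arXiv:2612.16693.
5. C. Clark, R. S. Laugesen, *Brunn–Minkowski inequalities for Riesz capacity in all dimensions*, arXiv:2611.19258.
6. Su, Sun, Xiong, *A proof of a Pólya–Szegő conjecture: a PDE approach to capacity inequalities*, arXiv:2611.26633.
7. V. Maz'ya, *Seventy five (thousand) unsolved problems in analysis and partial differential equations*, Integral Equations Operator Theory 90 (2018).
8. *Sharp comparison between the perimeter and its fractional analogue in two dimensions*, arXiv:2609.14513.
9. X. Lin, D. Yang, S. Yang, W. Yuan, Y. Zhang, *A sharp planar fractional isoperimetric inequality*, arXiv:2609.19052.
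10. *Balls maximize fractional perimeter at fixed perimeter in $\mathbb R^3$*, arXiv:2612.14454.
11. N. S. Landkof, *Foundations of Modern Potential Theory*, Springer, 1972.
12. R. M. Blumenthal, R. K. Getoor, *Markov Processes and Potential Theory*, Academic Press, 1968.
13. P. Mattila, *Orthogonal projections, Riesz capacities, and Minkowski content*, Indiana Univ. Math. J. 39 (1990).
14. F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.
15. L. Caffarelli, L. Silvestre, *An extension problem related to the fractional Laplacian*, Comm. Partial Differential Equations 32 (2007).
16. E. Cinti, R. Ognibene, B. Ruffini, *A quantitative stability inequality for fractional capacities*, arXiv:2107.08257.
17. B. Sz.-Nagy, *Über Parallelmengen nichtkonvexer ebener Bereiche*, Acta Sci. Math. (Szeged) 20 (1959).
18. L. E. Payne, H. F. Weinberger, *Some isoperimetric inequalities for membrane frequencies and torsional rigidity*, J. Math. Anal. Appl. 2 (1961).
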